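\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\check{\mathbb T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}

\title[Arnold diffusion without cylinders]{Arnold diffusion in arbitrary degrees of freedom without invariant cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Cheng and Xue that Arnold diffusion is cusp-residual for convex Hamiltonians
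$$H(x,y)=h(y)+\eps P(x,y),\qquad x\in\T^n,\ y\in\R^n,\quad n\ge3.$$
The main step is an elementary bound on the covering numbers of the set of all weak KAM solutions, valid after a random perturbation of the potential. It removes the need for invariant cylinders, reduction of order and resonances of multiplicity above two. The proof works in $C^r$ for $2\le r\le\infty$.
\end{abstract}
\maketitle

\section{Introduction}

We study the Hamiltonian
\begin{equation}\label{ham}
H(x,y)=h(y)+\eps P(x,y),\qquad (x,y)\in T^*\T^n,\quad \T^n=\R^n/\Z^n,\quad n\ge3.
\end{equation}
Here $h$ and $P$ are $C^r$ with $2\le r\le\infty$, the Hessian of $h$ is positive definite, and $\min h=h(0)=0$. After constructing his example \cite{A}, Arnold conjectured that a typical system \eqref{ham} has orbits whose action $y$ travels between any two prescribed regions of an energy level. Cheng and Xue \cite{CX} established a cusp-residual version of this for all $n$. Our purpose is a simpler proof of their theorem.

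Fix $E>0$, $\varrho>0$, points $y_1,\dots,y_M\in h^{-1}(E)$, and a closed ball $B\supset\{h\le E+1\}$. Let $\mathfrak X$ be either $C^r(\T^n\times B)$ or $C^r(\T^n)$, and let $\mathfrak S_1$ be its unit sphere. If $r=\infty$, we take the sphere of any fixed $C^s$ norm, with the $C^\infty$ topology.

\begin{defi}
A perturbation $Q\in\mathfrak X$ is \emph{diffusive} if $h+Q$ has an orbit of energy $E$ whose action visits each ball $B_\varrho(y_i)$ at arbitrarily large times.
\end{defi}

Such an orbit visits the balls in any prescribed order.

\begin{theo}\label{main}
There are an open-dense set $\mathfrak U\subset\mathfrak S_1$ and a lower semicontinuous function $P\mapsto a_P>0$ on $\mathfrak U$ with the following properties.
\begin{enumerate}
\item The diffusive perturbations form an open-dense subset of the open cusp
$\{\eps P: P\in\mathfrak U,\ 0<\eps<a_P\}$.
\item For $P$ in a residual subset of $\mathfrak U$, the set of $\eps$ for which $\eps P$ is diffusive is open-dense in $(0,a_P)$.
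\end{enumerate}
\end{theo}

Item (1) is cusp-residual genericity as in \cite{M04,BKZ}, and item (2) is cusp-residual genericity as defined in \cite{C}. The definition printed in \cite{CX} differs from the latter in one respect: it asks for an open-dense, rather than residual, set of directions $P$ in item (2). The Kuratowski--Ulam argument that concludes \cite{CX} yields a residual set, and the change cannot be made.

\begin{pro}\label{sharp}
Let $n=3$ and $h=|y|^2/2$, and take two small balls with distinct centers on $h^{-1}(E)$. There is a dense set of $P$ in the unit sphere of $C^r(\T^3\times B)$ such that, for all sufficiently small $\eps>0$, no orbit of $h+\eps P$ visits both balls.
\end{pro}

Thus Theorem \ref{main} is the main theorem of \cite{CX}, for both function spaces, with this necessary correction. We do not decide whether the printed variant holds for the smaller space $C^r(\T^n)$.

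Variational constructions of diffusion go back to Mather \cite{M93,M04}, and were developed by Bernard \cite{Be1} and by Cheng and Yan \cite{CY1,CY2}. Their main difficulty is genericity, because a continuum of barrier functions must be made nondegenerate at once. Cheng and Yan solved this by showing that the barriers form a family of finite box dimension. Their proof uses the ordering of invariant circles on a two-dimensional normally hyperbolic cylinder. Such cylinders are accordingly central in the treatments of \emph{a priori} stable systems \cite{BKZ,C,KZ1}. To produce them for $n>3$, one follows resonances of multiplicity $n-2$ arranged in a hierarchy \cite{CX,KZ2}. In \cite{CX} this entails repeated reduction of order and a separate mechanism at complete resonances.

We obtain the dimension bound with no cylinder. A random potential rarely allows $n+1$ long minimizing curves to stay apart from one another. A weak KAM solution is then determined, up to a small error, by its approximate cohomology class and a bounded number of its values (Lemmas \ref{sep} and \ref{entropy}). To our knowledge this argument is new. It shows that Arnold's mechanism is generically available inside every rational flat of Mather's $\al$-function. One resonance relation suffices to create such a flat. We may therefore follow a path of simple resonances that meets only double resonances, whatever $n$ is.

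The other ingredients are versions of known ones, proved here in the form we need.
\begin{enumerate}
\item The passage from a dimension bound to genericity follows the strategy of \cite{CY1,CY2}. The probabilistic step resembles the isolation lemma of \cite{MVV}.
\item The connecting lemma combines the Arnold and Mather mechanisms of \cite{Be1}. Finite covers and chains of static classes are used as in the work of Fathi and in \cite{CP}.
\item The averaging step uses the semiconcavity estimate of \cite{BKZ} and perturbed test functions \cite{Ev}. Related limit theorems are in \cite{KZ2,Be2}.
\item At a double resonance we change channel near the critical energy, as suggested by Mather and carried out in \cite{KZ1}. The change is made by cohomological equivalence, as in \cite{C}.
\end{enumerate}
Apart from classical weak KAM theory and Baire category, we quote only Hedlund's lemma and the theorem of Bernard and Contreras \cite{BC}, both on $\T^2$.

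Section \ref{Smain} derives Theorem \ref{main} from three statements. Section \ref{Shom} treats homogenization and single resonances, Section \ref{Sdouble} treats double resonances, and Section \ref{Schain} assembles the transition chain. Appendix \ref{Aweak} lists the facts (W1)--(W5) of weak KAM theory that we use. Appendix \ref{Aconn} constructs connecting orbits, Appendix \ref{Agen} proves genericity, and Appendix \ref{Asharp} proves Proposition \ref{sharp}.

\section{Proof of the main theorem}\label{Smain}

\subsection{Conventions and notations}
We modify $h$ outside $B$ so that its Hessian lies between two positive constants. We multiply $P$ by a cutoff in $y$ that is supported in $B$ and equals $1$ on $\{h\le E+\frac12\}$. For small $\eps$ this does not affect the energy level $E$. Write $\omega=\nabla h$. Let $\cH$ be the set of Hamiltonians $h+Q$ with $\|Q\|_{C^2(\T^n\times\R^n)}<\eps_0$, where $\eps_0$ is small and fixed.

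Let $H$ be a Tonelli Hamiltonian with Lagrangian $L$. Curves and functions are lifted to $\R^n$. At energy $e$, the action of a curve is $A(\gamma)=\int(L+e)\,dt$. A Lipschitz function $u$ is a \emph{subsolution} if $H(x,du)\le e$ almost everywhere. Equivalently, its increment along each curve is at most the action, and the curve is \emph{calibrated} if equality holds. A subsolution is a \emph{backward solution} if every point is the end of a calibrated curve defined on $(-\infty,0]$. \emph{Forward solutions} are defined with $[0,\infty)$. These curves are the \emph{rays} of the solution.

We work on the cover $\cT=\R^n/2\Z^n$. A function $u$ has \emph{class} $c$ if $u-c\cdot x$ is $2\Z^n$-periodic, and is \emph{basic} if $u-c\cdot x$ is $\Z^n$-periodic. The least energy admitting a subsolution of class $c$ is $\al(c)$. Unless stated otherwise, objects of class $c$ are taken at this energy. The Aubry set $\cA(c)$ and its static classes are regarded as subsets of $\cT$. For a backward solution $u$ and a forward solution $w$ of the same class, $\cI(u,w)\subset\cT$ is the set of minimum points of $u-w$.

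For $H\in\cH$, the set $S=\al^{-1}(E)$ bounds a convex body with $0$ in its interior. Let $\pi$ be the radial projection onto $S$. By (W1), $\pi(y)=y+O(\|Q\|_{C^0})$ for $y\in h^{-1}(E)$.

\subsection{The choice of the frequency path}
The \emph{rank} of $y$ is the rank of the lattice $\Lambda(y)=\{l\in\Z^n:l\cdot\omega(y)=0\}$. The map $\omega/|\omega|$ is a $C^1$ diffeomorphism from $h^{-1}(E)$ to the unit sphere. An \emph{arc} is the preimage of a great-circle arc shorter than a half circle. We may assume $M\ge2$.

\begin{lem}\label{path}
There is a connected finite union $\Gamma$ of arcs, containing a point $y_i^*\in B_{\varrho/2}(y_i)$ for each $i$, such that on each arc:
\begin{enumerate}
\item some primitive $k\in\Z^n$ satisfies $k\cdot\omega\equiv0$, and every point has rank one or two;
\item for $l\in\Z^n\setminus\Z k$, the function $l\cdot\omega$ has at most one zero, and this zero is simple.
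\end{enumerate}
\end{lem}

\begin{proof}
Choose pairwise independent primitive vectors $k_i$ such that $k_i^\perp$ passes close to $\omega(y_i)$. Choose $\nu_i\in k_i^\perp\cap k_{i+1}^\perp$ with exactly two independent resonances. The vectors of $k_i^\perp$ with three resonances form countably many subspaces $Z$ of dimension $n-3$. None contains $\nu_{i-1}$ or $\nu_i$, and $Z+\R\nu_{i-1}$ and $Z+\R\nu_i$ are proper subspaces of $k_i^\perp$. Pick $y_i^*$ of rank one near $y_i$, with $\omega(y_i^*)$ in $k_i^\perp$ but outside all these subspaces. Join its direction to those of $\nu_{i-1}$ and $\nu_i$. This gives (1). For (2), note that $l$ is a nonzero linear form on the plane of the great circle.
\end{proof}

Given $y$ and a lattice $\Lambda\ne0$, let $\Lambda_\R$ be its span and $X=\Lambda^\perp$. Let $K(p)=\frac12D^2h(y)p\cdot p$, and let $U$ be the average of $P(\cdot,y)$ along $X$. The \emph{slow system} is $K+U$ on the cotangent bundle of the torus $\R^n/(X+\Z^n)$, whose fiber is $\Lambda_\R$. Its $\al$-function is written $\bar\al$.

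We call $P$ \emph{nondegenerate} if two conditions hold:
\begin{itemize}
\item on each arc, the Fourier coefficient $\hat P_k(y)$ has no zero;
\item at each point $y\in\Gamma$ of rank two, the slow system for $\Lambda(y)$ is regular in the sense of Definition \ref{regular}.
\end{itemize}

For any $P$, the function $P+V$ is nondegenerate for a residual set of $V\in C^\infty(\T^n)$. Indeed, the first condition is open, and it is dense because the $C^1$ curve $\hat P_k(y)$ has measure zero in $\mathbb C$. The second concerns countably many points. At each of them it is residual by Lemma \ref{regres}, since averaging is an open map between spaces of smooth functions. Nondegeneracy is also invariant under multiplication by positive constants.

\subsection{The abstract variational framework}

\begin{defi}
A Hamiltonian $H\in\cH$ is \emph{typical} if for every $c\in S$:
\begin{enumerate}
\item[(T1)] $\cA(c)$ has finitely many static classes;
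\item[(T2)] for every backward solution $u$ and forward solution $w$ of class $c$, the set $\cI(u,w)\setminus\cA(c)$ consists of finitely many calibrated curves.
\end{enumerate}
\end{defi}

\begin{theo}[Appendix \ref{Agen}]\label{generic}
Let $H\in\cH$ and let $s\ge2$ be an integer. Then $H+V$ is typical for a residual subset of $\{V\in C^s(\T^n):H+V\in\cH\}$.
\end{theo}

Below, $W$ denotes an open flow-invariant subset of $H^{-1}(E)\subset T^*\T^n$. We say that $W$ \emph{reaches} $c\in S$ if it contains the orbit of a ray of some forward solution of class $c$. We write $c\sim c'$ if the same sets $W$ reach $c$ and $c'$.

\begin{defi}
Let $k$ be a primitive integer vector. A class $c$ is \emph{$k$-locked} if $\al$ is constant on $[c-sk,c+sk]$ for some $s>0$. It is \emph{locked} if it is $k$-locked for some $k$.
\end{defi}

\begin{defi}
Let $u$ be a backward solution of class $c$ and $w$ a forward solution of class $c'$. Let $D=D_0+X$ be a convex set of dimension $n-1$, where $D_0$ is compact and $X$ is a rational subspace, possibly $0$. We call $D$ a \emph{gate} for $(u,w)$ if:
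\begin{enumerate}
\item[(G1)] $c-c'\in X^\perp$, and $\al(c'')<\al(c)$ for some $c''\in c+X^\perp$;
\item[(G2)] the minimum points of $(u-w)|_D$ lie in the relative interior of $D$, and all rays of $u$ and $w$ at these points cross $D$ transversally in the same direction.
\end{enumerate}
\end{defi}

For compact $D$, condition (G2) persists under locally uniform approximation of $u$ and $w$ by solutions, since limits of rays are rays.

\begin{theo}[Appendix \ref{Aconn}]\label{connect}
Let $H$ be typical.
\begin{enumerate}
\item If a backward solution of class $c\in S$ and a forward solution of class $c'\in S$ have a gate, then every $W$ that reaches $c$ also reaches $c'$.
\item A locked class in $S$ is equivalent to all nearby classes in $S$. Hence all members of a connected set of locked classes in $S$ are equivalent.
\end{enumerate}
\end{theo}

\subsection{Existence of the transition chain}

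\begin{theo}[Section \ref{Schain}]\label{chain}
Let $P$ be nondegenerate, let $P_j\to P$ in $C^2$, and let $\eps_j\downarrow0$. Suppose that each $H_j=h+\eps_jP_j$ is typical, and denote its radial projection by $\pi_j$. Then $\pi_j(y_1^*)\sim\dots\sim\pi_j(y_M^*)$ for large $j$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W_i$ be the union of the orbits of energy $E$ that visit $B_\varrho(y_i)$. These sets are open and invariant. By Poincar\'e recurrence, a small perturbation is diffusive if and only if $\bigcap W_i\ne\emptyset$. This condition involves a finite piece of one orbit on a regular energy level. So the set $\mathfrak D$ of small diffusive perturbations is $C^2$-open.

Let $P$ be nondegenerate. By Theorem \ref{chain} there is $\delta>0$ such that the classes $c_i=\pi(y_i^*)$ are equivalent whenever $0<\eps<\delta$, $\|P'-P\|_{C^2}<\delta$ and $h+\eps P'$ is typical. If $\delta$ is small, Lemma \ref{semi} shows that all rays of class $c_i$ lie in $W_i$. In particular $W_1$ reaches $c_1$. If $W_1\cap\dots\cap W_i$ reaches $c_i$, then it reaches $c_{i+1}$, and so $W_1\cap\dots\cap W_{i+1}$ reaches $c_{i+1}$. By induction $\eps P'\in\mathfrak D$.

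Now drop the assumption that $h+\eps P'$ is typical. By Theorem \ref{generic}, $\eps P'+V\in\mathfrak D$ for some arbitrarily $C^s$-small $V$. Since $\mathfrak D$ is $C^2$-open, $V$ can be taken smooth. As $s$ is arbitrary, $\eps P'$ lies in the closure $\overline{\mathfrak D}$ of $\mathfrak D$ in $\mathfrak X$.

For $P\in\mathfrak S_1$, let $a_P$ be the supremum of those $a\le\eps_0$ such that $\eps P'\in\overline{\mathfrak D}$ for all $\eps\in(0,a)$ and all $P'$ in some neighborhood of $P$. This function is lower semicontinuous, and it is positive on the dense set of nondegenerate $P$. Item (1) follows with $\mathfrak U=\{a_P>0\}$. The non-diffusive pairs $(P,\eps)$ in the cusp form a nowhere dense set, so (2) follows from the Kuratowski--Ulam theorem \cite[Theorem 15.1]{Ox}.
\end{proof}

\section{Homogenization and single resonances}\label{Shom}

The results of this section hold in every dimension and do not involve $E$.

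\begin{lem}\label{split}
Suppose $\al(c\pm sk)=\al(c)$, with $s\neq0$ and $k$ primitive. Let $v$ and $\psi$ be subsolutions of classes $c$ and $c+sk$. Then $\psi-v$ is constant modulo $2s$ on each static class of $c$. If $m\in\Z^n$ and $k\cdot m=1$, then $a$ and $a+m$ lie in different static classes for every $a\in\cA(c)$.
\end{lem}

\begin{proof}
Let $\psi^-$ be a subsolution of class $c-sk$. Let $\chi\in C^1(\R)$ have period $4s$ and satisfy $|\chi'|\le\frac12$. By convexity, $\frac12(\psi+\psi^-)+\chi(\psi-\psi^-)$ is a subsolution of class $c$. By (W2), on each static class $\psi-\psi^-$ is constant modulo $4s$, and $\frac12(\psi+\psi^-)-v$ is constant. This gives the first claim. If $v$ and $\psi$ are basic, translation by $m$ adds $s$ to $\psi-v$, which gives the second.
\end{proof}

Let $H_j=h+\eps_jP_j$, with $\eps_j\downarrow0$ and $P_j\to P$ in $C^2$. Let $y_j\to y$, and suppose that a lattice $\Lambda\ne0$ satisfies
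\begin{equation}\label{res}
l\cdot\omega(y_j)=0\quad(l\in\Lambda),\qquad |l\cdot\omega(y_j)|/\sqrt{\eps_j}\to\infty\quad(l\in\Z^n\setminus\Lambda).
\end{equation}
We decompose vectors as $p=p'+p''$, where $p'\in\Lambda_\R$ and $p''$ is $K$-orthogonal to $\Lambda_\R$. We call $p'$ the \emph{slow part} of $p$.

\begin{lem}\label{hom}
Let $c_j=y_j+\sqrt{\eps_j}\,p_j$ with $p_j\to p$.
\begin{enumerate}
\item $\al_j(c_j)=h(y_j)+\sqrt{\eps_j}\,\omega(y_j)\cdot p_j+\eps_j\big(K(p'')+\bar\al(p')+o(1)\big)$.
\item Let $u_j$ be backward solutions of class $c_j$ with $u_j(0)=0$. A subsequence of $v_j=(u_j-y_j\cdot x)/\sqrt{\eps_j}$ converges locally uniformly to $p''\cdot x+\bar v$, where $\bar v$ is a backward solution of the slow system of class $p'$. The same holds for forward solutions.
\item Suppose $p'$ is $k$-locked for the slow system. Suppose also that $\Lambda$ has rank one, or that $p'$ has finitely many static classes. Then $c_j$ is $k$-locked for large $j$.
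\end{enumerate}
\end{lem}

\begin{proof}
We may pass to subsequences throughout. By Lemma \ref{semi}, the $v_j$ are uniformly Lipschitz and uniformly semiconcave. So we may assume that $v_j\to v$ and that $dv_j\to dv$ almost everywhere. Put
$$\Omega_j=\omega(y_j)/\sqrt{\eps_j}\in X,\qquad e_j=(\al_j(c_j)-h(y_j))/\eps_j-\Omega_j\cdot p_j.$$
By Taylor's formula, the equation $H_j(x,du_j)=\al_j(c_j)$ reads
\begin{equation}\label{cell}
\Omega_j\cdot(dv_j-p_j)+K(dv_j)+P(x,y)=e_j+o(1).
\end{equation}
The first term has mean zero. Hence $e_j$ is bounded, and then so is the first term. By \eqref{res}, the Fourier coefficients of $v_j-p_j\cdot x$ at frequencies outside $\frac12\Lambda$ tend to zero. Thus $v=p''\cdot x+\bar v$, with $\bar v$ invariant along $X$. Averaging \eqref{cell} along $X$ removes the first term. In the limit, $K(p'')+K(d\bar v)+U=\lim e_j$ almost everywhere. Since $\bar v$ is semiconcave, (1) and (2) follow from (W1). Forward solutions are treated in the same way.

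For (3), let $s\ne0$ be small. Average a subsolution of class $p'$ as in (W2) with a $C^1$ subsolution of class $p'+2sk$. We obtain a $C^1$ subsolution $\psi$ of the slow system, of class $p'+sk$, that is strict outside $\cA(p')$.

The compact set $Z=(\psi-\bar v)(\cA(p'))\subset\R/2s\Z$ is not the whole circle. With finitely many static classes, it is finite by Lemma \ref{split}. In rank one, $\cA(p')$ is the set of maxima of $U$. The Lipschitz function $\psi-\bar v$ has derivative zero there, so $Z$ has measure zero.

Choose $\chi\in C^1(\R)$ such that $\chi'$ has period $2s$, takes values in $[0,1]$, has mean $\lambda>0$, and has support disjoint from $Z$. There is $\kappa>0$ such that $K(d\psi)+U\le\bar\al(p')-2\kappa$ wherever $\psi-\bar v$ is near this support. Approximate $P(\cdot,y)-U$ within $\kappa$ by a trigonometric polynomial $R$ with no frequency in $\Lambda$. Solve $\Omega_j\cdot d\zeta_j=-R$ term by term. By \eqref{res}, $\zeta_j\to0$ in $C^1$.

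Put $\psi_j=\psi+(p_j-p')\cdot x+\zeta_j$, so that $\psi_j-v_j\to\psi-\bar v$ uniformly. Substitute $\psi_j$ for $v_j$ in the left side of \eqref{cell}. The result is at most $e_j-\kappa+o(1)$ wherever $\chi'(\psi_j-v_j)\ne0$. By convexity of $H_j$, the function
$$y_j\cdot x+\sqrt{\eps_j}\,\big(v_j+\chi(\psi_j-v_j)\big)$$
is therefore a subsolution at energy $\al_j(c_j)$ for large $j$. Its class is $c_j+\sqrt{\eps_j}\lambda sk$. This holds for both signs of $s$ and $\al_j$ is convex, so $c_j$ is $k$-locked.
\end{proof}

\begin{cor}\label{single}
\begin{enumerate}
\item If \eqref{res} holds with $\Lambda=\Z k$, and if $\hat P_k(y)\ne0$ and $p_j\to0$, then $c_j$ is $k$-locked for large $j$.
\item Let $K+U$ be a system on $T^*\T^2$ with finitely many static classes for every class. Then its $k$-locked classes form an open set. If $\hat U_k\ne0$ and $q\ne0$ is $K$-orthogonal to $k$, this set contains $Rq$ for all large $R$.
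\end{enumerate}
\end{cor}

\begin{proof}
In (1), the slow potential is a nonconstant function on a circle. So $\bar\al=\max U$ near $0$, and Lemma \ref{hom}(3) applies. For (2), the $\al$-function of $K+\eps U$ at $\sqrt\eps\,p$ is $\eps\bar\al(p)$. Openness is thus Lemma \ref{hom}(3) with $h=K$, $y_j=0$ and $\Lambda=\Z^2$. The last claim is (1) with $h=K$, $y_j=q$ and $\eps=R^{-2}$.
\end{proof}

\section{Dynamics around double resonances}\label{Sdouble}

Consider $K+U$ on $T^*\T^2$, normalized by $\max U=0$. For $e\ge0$, let $\sd_e$ be the Jacobi distance on $\R^2$, that is, the least action at energy $e$. For primitive $g\in\Z^2$, put $\ell_e(g)=\min_x\sd_e(x,x+g)$. The minimum points form the union $Z_e(g)\subset\T^2$ of the shortest loops in the class $g$.

Hedlund's lemma \cite{H} says that, for a Riemannian metric on $\T^2$, the shortest length in the class $mg$ is $m$ times that in the class $g$. By duality,
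\begin{equation}\label{hed}
\ell_e(g)=\max\{p\cdot g:\bar\al(p)\le e\}.
\end{equation}
This extends to $e=0$ by letting $e\downarrow0$. Let $F_e(g)$ be the set of $p$ that attain the maximum. It is a point or a segment, on which $\bar\al=e$. By (W2), $Z_e(g)$ lies in the Aubry set of each $p\in F_e(g)$.

\begin{defi}\label{regular}
The system is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $U$ has a unique maximum point $o$;
\item[(R2)] every class has finitely many ergodic minimizing measures, and hence finitely many static classes;
\item[(R3)] for each primitive $g$, all shortest loops in the class $g$ at $e=0$ have the same image.
\end{enumerate}
\end{defi}

\begin{lem}\label{regres}
The system $K+U+V$ is regular for a residual set of $V\in C^\infty(\T^2)$.
\end{lem}

\begin{proof}
Condition (R1) is residual. The theorem of \cite{BC} states that, for a Tonelli Lagrangian on a closed manifold and a residual set of smooth potentials, every cohomology class has at most $1+b_1$ ergodic minimizing measures, where $b_1$ is the first Betti number. This gives (R2).

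Among potentials satisfying (R1), the distance $\sd_0$ varies continuously, so $Z_0(g)$ is upper semicontinuous. By Fort's theorem, it is continuous at a residual set of potentials. Let $U$ be one of these, and let $\gamma$ be a shortest loop. Take a smooth $\phi\ge0$ that vanishes exactly on $\gamma\cup\{o\}$. For $U-t\phi$ with $t>0$, the set $Z_0(g)$ is the image of $\gamma$. By continuity the same is true for $U$.
\end{proof}

From now on the system is regular. For $e>0$ the next lemma is classical; see \cite{Ba}.

\begin{lem}\label{edge}
Let $e\ge0$, and let $k\perp g$ be primitive. If $Z_e(g)$ is a finite union of disjoint simple loops, then $F_e(g)$ is a nontrivial segment, and its interior points are $k$-locked.
\end{lem}

\begin{proof}
Choose a closed annulus in the class $g$ that misses $Z_e(g)$ and $o$. The loops in the class $g$ that meet it are longer than $\ell_e(g)$ by a definite amount. So we can raise $U$ slightly inside the annulus without changing $\ell_e(g)$. Apply \eqref{hed} to the new potential. We get a subsolution for $U$, with class in $F_e(g)$, that is uniformly strict on a smaller annulus. We may add to its differential any small multiple of a closed form of class $k$ supported there.
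\end{proof}

Let $\cL$ be the set of locked classes, which is open by Corollary \ref{single}. The flat $F=\{\bar\al=0\}$ has $0$ in its interior, because small closed forms that vanish near $o$ give subsolutions. Let $\cL_0$ be the component of $\cL$ that contains the interior of $F$.

\begin{pro}\label{double}
Let $\hat U_k\ne0$, with $k$ primitive, and let $q\ne0$ be $K$-orthogonal to $k$. Let $\cL_1$ be the component of $\cL$ that contains $Rq$ for large $R$. Then either $\cL_1=\cL_0$, or there are classes $p_0\in\cL_0$ and $p_1\in\cL_1$ and a segment $I\subset\R^2$ such that:
\begin{enumerate}
\item $\bar\al(p_0)=\bar\al(p_1)>0$;
\item $I$ satisfies \textup{(G2)} for every basic backward solution of either class and every basic forward solution of the other.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{The channel.} Take a primitive $g\perp k$ with $q\cdot g>0$. Let $\mathcal C$ be the open set of $k$-locked classes with $p\cdot g>\ell_0(g)$. For $e>0$, the shortest loops are periodic orbits that carry minimizing measures. They are simple and disjoint by the graph property, and finite in number by (R2). By Lemma \ref{edge}, $\mathcal C$ meets each line $p\cdot g=\ell_e(g)$, $e>0$, in a nonempty interval, namely the interior of $F_e(g)$. Hence $\mathcal C$ is connected. It contains $Rq$ for large $R$, so $\mathcal C\subset\cL_1$.

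Suppose $F_0(g)$ is a nontrivial segment. A small disk of $k$-locked classes around its midpoint meets both $\mathcal C$ and the interior of $F$, so $\cL_1=\cL_0$. We may therefore assume $F_0(g)=\{p^*\}$. Then $F_e(g)\to p^*$ as $e\downarrow0$.

\emph{The Aubry set of $p^*$.} In this paragraph we work on $\T^2$. A nonconstant static curve that tends to $o$ at both ends closes up to a simple loop. If $g'$ is its class, its length is $p^*\cdot g'>0$. So $g'$ is primitive, the loop is shortest in its class, and $p^*\in F_0(g')$. By (R3) there is at most one such loop in each class, and two different ones have independent classes.

By (R3) and Lemma \ref{edge}, a shortest loop in the class $g$ is not simple. It therefore passes through $o$ and contains two such loops $\gamma_1,\gamma_2$. Their lifts cut $\R^2$ into bounded regions, and every other nonconstant static curve stays in one region. Its action $\int-2U\,dt$ equals the increment of a subsolution, so it is finite. Hence this curve also tends to $o$ at both ends. Thus $\cA(p^*)$ is a single static class, made of $o$ and countably many loops.

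\emph{The segment.} Take a short segment $I$ transverse to $\gamma_1$ at a point other than $o$. All static curves that meet $I$ cross it in the same direction, so $I\cap\cA(p^*)$ is countable. Choose the endpoints of $I$ outside this set. By (W4), $I$ satisfies (G2) for all basic solutions of class $p^*$. By compactness, it does so for all basic solutions with classes in some neighborhood $N$ of $p^*$.

Let $g_1$ be the class of $\gamma_1$. By (R3) and Lemma \ref{edge}, $F_0(g_1)$ is a nontrivial segment, and it contains $p^*$. So there is a locked class in $N\cap\partial F$. A small disk around it lies in $N\cap\cL_0$, and $\bar\al$ takes all small positive values on this disk. It also takes all small positive values on $N\cap\mathcal C$. Choose $p_0$ and $p_1$ accordingly.
\end{proof}

\section{Proof of Theorem \ref{chain}}\label{Schain}

For $y,\tilde y\in\Gamma$, write $y\approx\tilde y$ if $\pi_j(y)\sim\pi_j(\tilde y)$ for all large $j$. This is an equivalence relation, and $\Gamma$ is connected. So it suffices to fix an arc, with its vector $k$, and to show that each point $y$ of the arc is equivalent to all nearby points of the arc.

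\subsection{Points of rank one}
For any $y_j\to y$ on the arc, \eqref{res} holds with $\Lambda=\Z k$. Moreover $\pi_j(y_j)=y_j+O(\eps_j)$. By Corollary \ref{single}(1) and a diagonal argument, $y$ has a neighborhood in the arc whose image under $\pi_j$ is locked for all large $j$. Theorem \ref{connect}(2) finishes this case.

\subsection{Points of rank two}
By Lemma \ref{path}(2), condition \eqref{res} still holds with $\Lambda=\Z k$ when $y_j\to y$ on the arc and $|y_j-y|/\sqrt{\eps_j}\to\infty$. The same diagonal argument gives $R_0$ such that, for large $j$, the class $\pi_j(\tilde y)$ is locked for all $\tilde y$ on the arc with
$$R_0\sqrt{\eps_j}\le|\tilde y-y|\le1/R_0.$$
Fix one side of $y$ and a large $R\ge R_0$. Let $\tilde y_j$ be the point on that side at distance $R\sqrt{\eps_j}$ from $y$. It remains to show that $\pi_j(\tilde y_j)\sim\pi_j(y)$ for large $j$.

We now use Lemma \ref{hom} with $y_j=y$ and $\Lambda=\Lambda(y)$. Say that a sequence $c_j\in\al_j^{-1}(E)$ has \emph{position} $p$ if $(c_j-y)/\sqrt{\eps_j}\to p$. Positions lie in $\omega(y)^\perp$, which contains $\Lambda_\R$. Conversely, for $p\in\omega(y)^\perp$, the sequence $\pi_j(y+\sqrt{\eps_j}\,p+o(\sqrt{\eps_j}))$ has position $p$.

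\emph{Two sequences whose positions have slow parts in the same component of $\cL$ are equivalent for large $j$.} To see this, join the positions by a path in $\omega(y)^\perp$ whose slow part stays in $\cL$. Scale it by $\sqrt{\eps_j}$ and translate it by $y$. Join its ends to the given classes by segments of length $o(\sqrt{\eps_j})$, and apply $\pi_j$. By Lemma \ref{hom}(3) and compactness, the resulting path is locked for large $j$. Theorem \ref{connect}(2) gives the claim.

The sequence $\pi_j(y)$ has position $0\in\cL_0$. The sequence $\pi_j(\tilde y_j)$ has position $R\tau$, where $\tau$ is a unit tangent to the arc. By Lemma \ref{path}, the slow part $q$ of $\tau$ is nonzero and $K$-orthogonal to $k$. Apply Proposition \ref{double}. If $\cL_1=\cL_0$ we are done. Otherwise it suffices to find equivalent sequences with positions $p_0$ and $p_1$.

Put $c_j=\pi_j(y+\sqrt{\eps_j}\,p_0)$ and $c_j(t)=c_j+\sqrt{\eps_j}(tp_1-p_0)$. By Lemma \ref{hom}(1),
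$$\big(\al_j(c_j(t))-E\big)/\eps_j\to\bar\al(tp_1)-\bar\al(p_0).$$
The limit is negative at $t=0$ and changes sign at $t=1$. So there are $t_j\to1$ such that $c_j'=c_j(t_j)$ satisfies $\al_j(c_j')=E$. Condition (G1) holds for $c_j$ and $c_j'$, in either order, with $X=\Lambda^\perp$ and $c''=c_j(0)$.

Let $D\subset\R^n$ be the preimage of $I\subset\R^n/X$, and let $\nu\in\Lambda_\R$ be its normal, pointing in the direction of crossing. Take a basic backward solution $u_j$ of one of the two classes and a basic forward solution $w_j$ of the other, both vanishing at $0$. We check (G2) for large $j$, arguing along subsequences.

By Lemma \ref{hom}(2), $(u_j-w_j)/\sqrt{\eps_j}$ converges uniformly on $D$ to a difference $\bar u-\bar w$ of slow solutions, for which $I$ satisfies (G2). Hence the minimum points are interior for large $j$. A ray of $u_j$ at such a point has momentum $y+\sqrt{\eps_j}\,q_j$. By uniform semiconcavity, each limit $q_\infty$ of $q_j$ is a supergradient of $\bar u$ at a minimum point of $(\bar u-\bar w)|_I$. So $q_\infty$ is a convex combination of momenta of rays of $\bar u$ there, and $\nu\cdot\nabla K(q_\infty)>0$. Since $\nu\cdot\omega(y)=0$, the normal velocity of the ray is
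$$\nu\cdot\partial_yH_j=\sqrt{\eps_j}\,\big(\nu\cdot\nabla K(q_j)+o(1)\big)>0.$$
The same argument applies to $w_j$. Thus $D$ is a gate in both orders, and $c_j\sim c_j'$ by Theorem \ref{connect}(1). \qed

\appendix

\section{Facts from weak KAM theory}\label{Aweak}

Fix a class $c$. Let $\sd(x,x')$ be the infimum of the action at energy $\al(c)$ over curves from $x$ to $x'$ in $\R^n$, of any duration. The Ma\~n\'e potential is
$$\Phi(x,x')=\inf_{m\in2\Z^n}\big(\sd(x,x'+m)-c\cdot m\big).$$
It satisfies the triangle inequality. The static class of $a\in\cA(c)$ is the set of $x$ with $\Phi(a,x)+\Phi(x,a)=0$. Put $u_a=\Phi(a,\cdot)$ and $w_a=-\Phi(\cdot,a)$. The following facts are classical \cite{F,CI,FS}. Each has a time-reversed version.

\begin{enumerate}
\item[(W1)] The function $\al$ is convex, and $|\al-h|\le\|Q\|_{C^0}$ if $H=h+Q$. Every class has a basic backward solution. Calibrated curves are orbits. At their interior points the subsolution is differentiable, and its differential is the momentum. Normalized subsolutions with bounded classes form a compact set. Limits of solutions and of calibrated curves are again such, also when $H$ varies in $C^2$. A semiconcave function of class $c$ that solves $H=e$ almost everywhere is a backward solution, and $e=\al(c)$. Its supergradients at a point are the convex combinations of the momenta of its rays there.

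\item[(W2)] There is a basic $C^1$ subsolution of class $c$ that is strict exactly outside $\cA(c)$. Through each point of $\cA(c)$ passes a complete \emph{static curve}, which stays in its static class and is calibrated by all subsolutions of class $c$. Static classes are compact and carry minimizing measures. The difference of two subsolutions of class $c$ is constant on each static class.

\item[(W3)] For $a\in\cA(c)$, the function $u_a$ is a backward solution and $w_a$ is a forward solution. A forward ray accumulates on a single static class. It is calibrated by $w_b$ for $b$ in that class. If $u$ is a subsolution, then $\bar u=\min_{a\in\cA(c)}(u(a)+u_a)$ is a backward solution with $\bar u\ge u$. Equality holds on every $u$-calibrated curve defined on $(-\infty,0]$.

\item[(W4)] The set $\cI(u,w)$ is a union of complete curves calibrated by both $u$ and $w$. For basic solutions it equals $\cA(c)$ if there is only one static class on $\T^n$. For $a,b\in\cA(c)$,
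$$\cI(u_a,w_b)=\{x:\Phi(a,x)+\Phi(x,b)=\Phi(a,b)\}.$$
This set contains a continuum joining $a$ to $b$ in $\cT$, namely a Hausdorff limit of minimizing curves.

\item[(W5)] Let $H\in\cH$ and $c\in S$. Then $\sd(x,x')$ is attained by an orbit segment of energy $E$, and the Peierls barrier is
$$\liminf_{m\in2\Z^n,\ |m|\to\infty}\big(\sd(x,x'+m)-c\cdot m\big)=\min_{b\in\cA(c)}\big(\Phi(x,b)+\Phi(b,x')\big).$$
\end{enumerate}

\begin{lem}[cf.\ \cite{BKZ}]\label{semi}
Let $H=h+Q$ with $\|Q\|_{C^2}\le\eps$ small. Backward solutions are $C\sqrt\eps$-semiconcave, and forward solutions are $C\sqrt\eps$-semiconvex. The momenta of rays of class $c$ lie within $C\sqrt\eps$ of $c$.
\end{lem}

\begin{proof}
We have $|L_{vv}|\le C$ and $|L_{xv}|+|L_{xx}|\le C\eps$. Let a ray $\gamma$ of $u$ end at $x$ with momentum $y$. Compare it with $\gamma(t)+(1+t/T)z$ on $[-T,0]$. This gives
$$u(x+z)\le u(x)+y\cdot z+C(T^{-1}+\eps+\eps T)|z|^2.$$
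Take $T=\eps^{-1/2}$. Letting $\pm z$ run over the standard basis of $2\Z^n$ gives $|y-c|\le C\sqrt\eps$. The forward case is symmetric.
\end{proof}

\section{Variational construction of connecting orbits}\label{Aconn}

Here $H$ is typical and all classes lie in $S$. We say that $W$ reaches a static class if it contains a forward ray that accumulates on that class. The first lemma plays the role of the inclination lemma.

\begin{lem}\label{gate}
Let $D$ be a gate for $(u,w)$, of classes $c$ and $c'$. There are $b\in\cA(c)$ and a minimum point $x^*$ of $(u-w)|_D$ such that:
\begin{enumerate}
\item $u(x^*)=u(b)+\Phi(b,x^*)$;
\item every $W$ that reaches the static class of $b$ contains a ray of $w$ starting in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Choice of $b$.} Put $\mu(b)=\min_D(u_b-w)$. By (W3), the least value of $u(b)+\mu(b)$ on $\cA(c)$ is $\min_D(u-w)$. The relation $u(b')-u(b)=\Phi(b,b')$ defines a partial order $b\preceq b'$ on the finitely many static classes. Among the classes where the least value is attained, choose a maximal one, and let $b$ be a point of it.

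At every minimum point of $(u_b-w)|_D$ we have $u=u(b)+u_b$, and $(u-w)|_D$ is minimal there. Let $x^*$ be such a point, so that (1) holds. By maximality, $\Phi(b,b')+\mu(b')>\mu(b)$ for all $b'$ in other static classes.

Suppose that $W$ contains a ray $\gamma$ accumulating on the class of $b$. Choose an interior point $z$ of $\gamma$ so close to this class that
\begin{equation}\label{strict}
\Phi(z,b')+\mu(b')>\Phi(z,b)+\mu(b)=:J\qquad\text{for all $b'$ in other static classes.}
\end{equation}
By (W1), the continuation of $\gamma$ is the only ray of $w_b$ that starts at $z$.

\emph{The minimizers.} For $m\in2\Z^n$ and $x\in D$, put
$$J_m(x)=\sd(z,x+m)-c\cdot m-w(x).$$
By (W5) there are $|m_i|\to\infty$ with $\limsup J_{m_i}(x^*)\le J$. All classes near $c''$ have subsolutions at energy $E$, and $w-c''\cdot x$ is bounded on $D$. Hence, for some $\kappa>0$,
$$J_m(x)\ge\kappa|x+m|-(c-c'')\cdot m-C.$$
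So $J_{m_i}$ attains its minimum at some $x_i\in D$. Taking $x=x^*$ shows that $(c-c'')\cdot m_i\to\infty$. Since $c-c''\in X^\perp$, it follows that $|x_i+m_i|\to\infty$. By (G1) we may transfer a vector of $X\cap2\Z^n$ from $x_i$ to $m_i$. We can thus assume $x_i\to x\in D$.

Let $\xi_i$ be a minimal segment from $z$ to $x_i+m_i$. Its duration tends to infinity, while $A(\xi_i)-c\cdot m_i$ stays bounded. By the strict subsolution of (W2), $\xi_i$ spends a bounded time outside any given neighborhood of $\cA(c)$. Along a subsequence, its middle third therefore contains points that converge in $\cT$ to some $b'\in\cA(c)$. Cutting $\xi_i$ at these points gives
$$J\ge\limsup J_{m_i}(x_i)\ge\Phi(z,b')+\Phi(b',x)-w(x)\ge\Phi(z,b')+\mu(b').$$
By \eqref{strict}, $b'$ lies in the class of $b$, and all these inequalities are equalities. This has three consequences.
\begin{itemize}
\item The point $x$ minimizes $(u_b-w)|_D$, so it is interior to $D$.
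\item The initial parts of $\xi_i$ converge to a ray of $w_b$, that is, to $\gamma$. Since $W$ is open and invariant, it contains the orbit of $\xi_i$ for large $i$.
\item The final parts of $\xi_i-m_i$ subconverge to a ray of $u_b$ ending at $x$. This is also a ray of $u$, because $u\le u(b)+u_b$ with equality at $x$.
\end{itemize}

\emph{No corner.} For large $i$, the point $x_i$ is an interior minimum. Let $y^-$ be the final momentum of $\xi_i$, and let $y^+$ be the initial momentum of a ray of $w$ at $x_i$. By the first variation formula, $y^+-y^-$ is normal to $D$. A normal line meets the strictly convex surface $H(x_i,\cdot)=E$ in at most two points, and at two distinct such points the normal velocities have opposite signs. By (G2), the normal velocities at $y^-$ and $y^+$ have the same sign for large $i$. Hence $y^-=y^+$. The ray of $w$ continues the orbit of $\xi_i$, so it lies in $W$.
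\end{proof}

Property (T2) supplies gates. Let $x_0\in\cI(u,w)\setminus\cA(c)$. The finitely many curves of this set are disjoint and injective in $\cT$, and they tend to $\cA(c)$ at both ends. So every small disk centered at $x_0$ and orthogonal to the curve through $x_0$ meets $\cI(u,w)$ only at $x_0$. Such a disk is a gate, with $X=0$ and $c''=0$. It remains a gate for nearby solutions with classes in $S$.

\begin{lem}\label{all}
If $W$ reaches $c$, then it reaches every static class of $c$.
\end{lem}

\begin{proof}
Let $\psi$ be the average of the $u_a$ over representatives of the static classes. The quantity $\Phi(a,b)-\psi(b)+\psi(a)$ depends only on the classes of $a$ and $b$, and it is positive when they differ. Suppose the lemma fails. Minimize this quantity over the pairs in which $a$ is reached and $b$ is not. By minimality, $\cI(u_a,w_b)$ meets no third static class. By (W4) it contains a point $x_0\notin\cA(c)$. Take a small gate $D$ at $x_0$.

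The class $b'$ provided by Lemma \ref{gate} satisfies $\Phi(a,b')+\Phi(b',x_0)=\Phi(a,x_0)$. So it lies in $\cI(u_a,w_b)$. It is not the class of $b$, since that would force $\Phi(b,x_0)+\Phi(x_0,b)=0$. So it is the class of $a$, and $W$ contains a ray of $w_b$ from some $x\in D$.

This ray accumulates on a class $b''$ with $\Phi(x,b'')+\Phi(b'',b)=\Phi(x,b)$. By the symmetric argument, only the class of $b$ satisfies this equation when $x=x_0$. By continuity and (T1), the same holds for all $x$ in a small enough $D$. Hence $b$ is reached, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connect}]
Item (1) follows from Lemmas \ref{gate} and \ref{all}. For (2), let $c$ be $k$-locked and let $c_j\to c$ in $S$. It suffices to show that $c_j\sim c$ along a subsequence.

Fix $m\in\Z^n$ with $k\cdot m=1$, and choose $a_j\in\cA(c_j)$. Consider the solutions $u_j=u_{a_j}$ and $w_j=w_{a_j+m}$ of class $c_j$. By (W4), $\cI(u_j,w_j)$ contains a continuum joining $a_j$ to $a_j+m$. Pass to limits. We get solutions $u,w$ of class $c$ and a continuum in $\cI(u,w)$ that joins some point $a$ to $a+m$.

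If this continuum were contained in $\cA(c)$, then by (T1) it would lie in one static class. This contradicts Lemma \ref{split}. So $(u,w)$ has a gate as above. For large $j$ it is also a gate for $(u_j,w)$ and for $(u,w_j)$. Now apply (1) twice.
\end{proof}

\section{The proof of genericity}\label{Agen}

Fix $s\ge2$, and let $\mathcal V=\{V\in C^s(\T^n):H+V\in\cH\}$. Adding $V$ to $H$ changes the action of a curve by $-\int V\,dt$. At energy $E$, the classes, the Lipschitz constants of subsolutions and the speeds of calibrated curves are bounded uniformly on $\mathcal V$.

Let $\eta$ be small, with $1/\eta$ an integer. Constants $C$ do not depend on $\eta$. Fix a partition of unity $\phi_q(x)=\phi((x-q)/\eta)$ on $\T^n$, indexed by the $\eta^{-n}$ points $q\in\eta\Z^n/\Z^n$. The supports have diameter less than $C_0\eta$. Put
$$T=\eta^{-(n+1)(2n+s+1)-1}.$$
A \emph{cell} is a closed cube of the grid $T^{-1}\Z^n$ in the space of classes.

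\subsection{Long minimizers cannot stay apart}

\begin{lem}\label{sep}
For $V_0\in\mathcal V$ and all small $\eta$, there is $V$ with $\|V-V_0\|_{C^s}\le C\eta$ such that $H+V$ has the following property. Let $\gamma_0,\dots,\gamma_n$ be segments of duration $T$, calibrated by subsolutions whose classes lie in $S$ and in one cell. Then two of them have projections to $\T^n$ at distance less than $C_0\eta$.
\end{lem}

\begin{proof}
For $t\in[0,1]^{\eta^{-n}}$, put $V_t=V_0+\eta^{s+1}\sum_qt_q\phi_q$, and let $A_t$ be the corresponding action. Suppose that the property fails for $V_t$. For each $i$ there is $q_i$ with $\int\phi_{q_i}(\gamma_i)\ge\eta^nT$. The other segments miss the support of $\phi_{q_i}$.

Fix the cell, the indices $q_0,\dots,q_n$, and all other coordinates of $t$. Let $t$ and $t'$ be two failures with these data. Let $\gamma_i$ be a segment for $t$, with class $c$ and displacement $\Delta$, so that $|\Delta|\le CT$. Then $A_t(\gamma_i)\le c\cdot\Delta+C$. For $t'$ there is a subsolution whose class $c'$ lies in the same cell, so $A_{t'}(\gamma_i)\ge c'\cdot\Delta-C$. Subtracting gives
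$$\eta^{s+1}(t'_{q_i}-t_{q_i})\int\phi_{q_i}(\gamma_i)\le C.$$
By symmetry, $|t_{q_i}-t'_{q_i}|\le C/(\eta^{n+s+1}T)$ for every $i$.

The failures with a given cell and given indices form a closed set. Apply Fubini's theorem, and sum over the cells and the indices. The set of all failures has measure at most
$$CT^n\,\eta^{-n(n+1)}\,(\eta^{n+s+1}T)^{-(n+1)}=C\eta<1.\qedhere$$
\end{proof}

\subsection{The covering number of the set of solutions}
For $u$ of class $c$, write $\tilde u=u-c\cdot x$. We use the distance $|c-c'|+\sup|\tilde u-\tilde u'|$.

\begin{lem}\label{entropy}
There is $\sigma=\sigma(n,s)$ with the following property. For $V$ as in Lemma \ref{sep}, the backward solutions of all classes in $S$, normalized by $u(0)=0$, can be covered by $\eta^{-\sigma}$ sets of diameter at most $C\eta$. The same holds for forward solutions.
\end{lem}

\begin{proof}
Divide the cells into cubes of side $\eta^{n+1}/T$. Let $\mathcal F$ be the family of backward solutions with class in $S$ and in one such cube. Put $T'=(2/\eta)^nT$.

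For $u,u'\in\mathcal F$, the difference $u-u'$ is nondecreasing along any $u$-calibrated curve. Since $|c-c'|T'\le C\eta$, we obtain:
\begin{equation}\label{mono}
\tilde u-\tilde u'\text{ drops by at most $C\eta$ along a $u$-calibrated segment of duration at most $T'$.}
\end{equation}

Call a segment a \emph{cycle} if it is calibrated by a member of $\mathcal F$, its duration lies in $[T,T']$, and its ends are within $\sqrt n\,\eta$ of each other in $\cT$. If $u$ calibrates a cycle, then by \eqref{mono} $\tilde u-\tilde u'$ oscillates by at most $C\eta$ on it, for every $u'\in\mathcal F$. By subtraction, the same is true of $\tilde u'-\tilde u''$ for any $u',u''\in\mathcal F$.

Take a maximal family of cycles whose projections to $\T^n$ are at mutual distance at least $C_0\eta$. By Lemma \ref{sep} it has at most $n$ members. Their $\Z^n$-translates are again cycles, and they give at most $n2^n$ cycles in $\cT$. Mark a point $z_i$ on each of these. Every cycle passes within $C_0\eta$ of a marked cycle. Hence, on any cycle, $\tilde u-\tilde u'$ is within $C\eta$ of one of its values at the $z_i$.

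Let $x$ be any point, and let $\gamma$ be a ray of $u$ ending at $x$. By the pigeonhole principle applied to $\gamma(0),\gamma(-T),\dots,\gamma(-T')$, the segment $\gamma|_{[-T',0]}$ contains a cycle. By \eqref{mono},
$$(\tilde u-\tilde u')(x)\ge\min_i(\tilde u-\tilde u')(z_i)-C\eta.$$
Exchanging $u$ and $u'$, we get
$$\sup|\tilde u-\tilde u'|\le\max_i|(\tilde u-\tilde u')(z_i)|+C\eta.$$
So the normalized members of $\mathcal F$ are covered by $(C/\eta)^{n2^n}$ sets of diameter at most $C\eta$. There are at most $C(T\eta^{-n-1})^n$ families $\mathcal F$, and $T$ is a fixed power of $1/\eta$. The forward case is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
We cover the atypical potentials by countably many closed nowhere dense subsets of $\mathcal V$.

\emph{Property \textup{(T1)}.} For $\tau\in\mathbb N$, consider the set of $V$ for which some subsolution with class in $S$ calibrates $n+1$ complete curves at mutual distance at least $1/\tau$ in $\T^n$. It is closed by (W1) and nowhere dense by Lemma \ref{sep}. Suppose some $c\in S$ has infinitely many static classes. Then $n+1$ of them have disjoint projections to $\T^n$, so $V$ lies in one of these sets.

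\emph{Property \textup{(T2)}: the exceptional sets.} Let $N=2\sigma+2$, with $\sigma$ taken to be an integer. For each ball in $\T^n$ with rational center and radius, fix a smooth function $\varphi\ge0$ that is positive exactly on that ball. Given $N$ such functions $\varphi_i$ and $\tau\in\mathbb N$, let $\mathcal B$ be the set of $V$ admitting the following:
\begin{itemize}
\item a backward solution $u$ and a forward solution $w$ of the same class $c\in S$, with $u\ge w$;
\item complete curves $\gamma_1,\dots,\gamma_N$ in $\{u=w\}$, calibrated by both, with $\gamma_i(0)\in[0,2]^n$;
\item the relations $\int\varphi_i(\gamma_i)\ge1/\tau$, and $\varphi_l(\gamma_i(\theta))=0$ unless $l=i$ and $|\theta|<1$.
\end{itemize}
The set $\mathcal B$ is closed by (W1).

Suppose (T2) fails for $V$. Then $\cI(u,w)\setminus\cA(c)$ contains $N$ curves that project to distinct orbits in $T^*\T^n$. By Lemma \ref{semi} their velocities are close to $\omega(c)$, so they are never opposite. At a given point, an orbit of energy $E$ is determined by its direction. The curves are not periodic, since they tend to $\cA(c)$. Hence all their intersections and self-intersections in $\T^n$ have nonparallel velocities, and there are only countably many of them.

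So each curve has a point that it visits only once and that the others miss. The curves tend to $\cA(c)$ at both ends, so a small ball around this point is visited only during one short passage of that curve. Thus $V$ lies in one of the countably many sets $\mathcal B$.

\emph{Property \textup{(T2)}: $\mathcal B$ is nowhere dense.} Fix $V_0\in\mathcal V$ and a small $\kappa>0$. Take $V$ from Lemma \ref{sep}. For $t\in[0,\kappa]^N$, put $V_t=V+\sum t_i\varphi_i$, with action $A_t$. Suppose $V_t\in\mathcal B$, with data $c,u,w,\gamma_i$.

Since $V_t\ge V$, both $u$ and $w$ are subsolutions for $H+V$ at energy $E$. The parts $\theta\le-1$ and $\theta\ge1$ of each $\gamma_i$ miss the perturbation, so they are calibrated for $H+V$ too. In particular $\al(c)=E$ for $H+V$. By (W3), the system $H+V$ has a backward solution $\bar u\ge u$ and a forward solution $\bar w\le w$ of class $c$, with $\bar u=u$ at $\gamma_i(-1)$ and $\bar w=w$ at $\gamma_i(1)$. Therefore
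\begin{equation}\label{test}
\bar u(\xi(-1))+A_t(\xi)-\bar w(\xi(1))\ge0\qquad\text{for all }\xi:[-1,1]\to\R^n,
\end{equation}
with equality for $\xi=\gamma_i|_{[-1,1]}$.

Subtract a common constant so that $\bar u(0)=0$. The case of equality shows that $\bar w(0)$ is bounded. The functions $\bar u$ and $\bar w$ are solutions of the one system $H+V$. So by Lemma \ref{entropy}, the pairs $(\bar u,\bar w)$ arising from all such $t$ lie in $C\eta^{-2\sigma-1}$ sets of diameter at most $C\eta$.

Let $t$ and $t'$ give pairs in the same set. Insert the segment $\gamma_i|_{[-1,1]}$ belonging to $t$ into the inequality \eqref{test} for $t'$. We obtain
$$0\le C\eta-(t_i'-t_i)\int\varphi_i(\gamma_i).$$
By symmetry, $|t-t'|\le C\tau\eta$. So the set of $t$ with $V_t\in\mathcal B$ has measure at most
$$C\tau^N\eta^{N-2\sigma-1}=C\tau^N\eta.$$
This is less than $\kappa^N$ for small $\eta$. As $\kappa$ is arbitrary, $V_0$ is a limit of potentials outside $\mathcal B$. \qed

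\section{Proof of Proposition \ref{sharp}}\label{Asharp}

The property in the proposition is invariant under positive scaling of $P$. So it suffices to approximate a trigonometric polynomial $P=\sum P_k(y)e^{2\pi ik\cdot x}$ with smooth, compactly supported coefficients. Fix a spherical shell in $B$ that contains both closed balls in its interior. By conservation of energy, orbits that visit the balls stay well inside the shell when $\eps$ is small.

On the unit sphere, choose a smooth simple closed curve that separates the radial projections of the balls. Make it avoid the intersections of the distinct great circles $k^\perp$, where $k\ne0$ runs over the frequencies of $P$. Near each point where it meets $k^\perp$, make it follow a meridian of the axis $k$.

Choose a smooth, compactly supported function $g(y)$ with opposite signs on the two closed balls. Require that, in the shell, its zero set be regular and equal to the cone over the curve. Near each crossing, let $\pm g$ be the longitude about $k$, up to a constant. Then for some $\delta>0$ we have $k\cdot\nabla g=0$ at the points of the shell where $|g|\le\delta$ and $|k\cdot y|\le\delta$.

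Let $\beta$ be an even cutoff, supported in $[-\delta,\delta]$ and equal to $1$ near $0$. Put
$$Z=\sum\beta(k\cdot y)P_k(y)e^{2\pi ik\cdot x}.$$
Then $\{Z,g\}=0$ where $|g|\le\delta$ in the shell, and $P-Z=y\cdot\partial_x\chi$ for a smooth $\chi$. Let $\Psi_\eps$ be the flow of $\dot x=-\partial_y\chi$, $\dot y=\partial_x\chi$. We have
$$(h+\eps Z)\circ\Psi_\eps=h+\eps P_\eps,$$
where $P_\eps$ is smooth in $(\eps,x,y)$ and $P_0=P$. Near the cone, this Hamiltonian has the first integral $g\circ\Psi_\eps$.

For small $\lambda>0$, the equation $f=g\circ\Psi_{\lambda f}(z)$ defines a smooth function $f(z)$, which tends to $g$ as $\lambda\to0$. Put $P'(z)=P_{\lambda f(z)}(z)$. Then $P'\to P$ in $C^\infty$ as $\lambda\to0$.

Fix $\lambda$, and let $\eps>0$ be small. In the shell, the hypersurface
$$\{g\circ\Psi_\eps=\eps/\lambda\}=\{f=\eps/\lambda\}$$
is regular and separates the two balls. On it, $h+\eps P'=h+\eps P_\eps$. When two Hamiltonians agree on a hypersurface, their vector fields differ there by a multiple of the characteristic direction, which is tangent to the hypersurface. So the hypersurface is invariant for $h+\eps P'$, and no orbit visits both balls. \qed

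\end{document}
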